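\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.9cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate,1]{label={(\arabic*)}}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coroll}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem{question}[thm]{Question}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}\newcommand{\cI}{\mathcal I}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}\newcommand{\cV}{\mathcal V}\newcommand{\fX}{\mathfrak X}
\newcommand{\PP}{\mathbb P}\newcommand{\ST}{\overline{\mathrm{ST}}}
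\DeclareMathOperator{\Hilb}{Hilb}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\coker}{coker}\DeclareMathOperator{\gr}{gr}

\begin{document}
\title{\textbf{Moduli of non-pure pairs and\\ the contractibility of rational curves}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fernandez Herrero and Makarova used moduli of non-pure sheaves to contract loci in Hilbert schemes of points. We remove the smoothness, integrality and normality hypotheses from their construction, and we replace their bound on normal bundles by a weaker saturation condition.
For a connected union of smooth rational curves the new condition is sharp. It holds exactly when the curves can be contracted to a point with $Rf_*\cO=\cO$, and exactly when their noncommutative deformation algebra is finite-dimensional. This proves the contraction conjecture of Brown and Wemyss, in every dimension.
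\end{abstract}

\tableofcontents

\section{Introduction}

We study the problem of contracting a prescribed family of subschemes, in the following form.

\begin{question}
Let $X$ be a projective scheme, let $\alpha$ be a finite union of connected components of $\Hilb(X)$, and let $\ell\geq1$. Consider the loci in $\Hilb^\ell(X)$ traced out by subschemes $Z$ moving inside a member $W$ of $\alpha$ with constant ideal sheaf $\cI_{Z/W}$. When can these loci be contracted by a morphism to a proper algebraic space?
\end{question}

For $\ell=1$ and a family of rational curves, this asks whether the curves can be contracted in $X$. On a smooth surface the answer is numerical \cite{Art62}. In higher dimension, Artin's theorem \cite{Art70} reduces the problem to formal neighbourhoods. These were analysed by Reid \cite{Rei83} for $(-1,-1)$- and $(0,-2)$-curves on threefolds, and by Jim\'enez \cite{Jim92} for smooth curves.

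Fernandez Herrero and Makarova \cite[Thm.~2.12]{FM} gave a modular answer under three hypotheses: $X$ is smooth; every member of $\alpha$ is integral, and is normal or a divisor; and the following condition holds.
\begin{itemize}
\item[(LR)] For $W,Y\in\alpha$, every nonzero map $\cI_W\to\cI_Y$ is an isomorphism, and $\Hom(\cI_W,G)=0$ for every rank one torsion-free sheaf $G$ on $Y$ with Hilbert polynomial $P_{\cO_Y}-\ell$.
\end{itemize}
They construct a stack of rank one sheaves whose proper good moduli space receives a morphism from $\Hilb^\ell(X)$. For one rational curve and $\ell=1$, condition (LR) says that the normal bundle has no positive summand. It therefore excludes flopping curves with normal bundle $\cO(1)\oplus\cO(-3)$, whose contractions have non-reduced fibres.

\paragraph{\textbf{Moduli of non-pure pairs.}}
A nonzero map $\cI_W\to G$ defines a thickening of $W$. We allow such maps, provided that they are surjective and that the thickenings again belong to $\alpha$. This is the main clause in the definition of a \emph{saturated} triple $(\alpha,\beta,\ell)$ (Definition~\ref{def:sat}). Here $\beta$ is a closed family of semistable sheaves, which takes the place of the sheaves $G$. Condition (LR) implies saturation (Proposition~\ref{prop:LR}).

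Our stack $\cU$ parameterizes maps $\sigma:F\to\cO_X$. The kernel of $\sigma$ is an iterated extension of stable factors of members of $\beta$, and its cokernel is the structure sheaf of a member of $\alpha$ or of $\Hilb^\ell(X)$.

\begin{thm}[see Theorem~\ref{thm:main}]\label{thm:intro1}
Let $X$ be any projective scheme and let $(\alpha,\beta,\ell)$ be saturated. Then $\cU$ is an algebraic stack of finite type containing $\Hilb^\ell(X)$ as an open substack. In characteristic $0$ it has a proper good moduli space $\Hilb^\ell(X)_{\alpha,\beta}$. The morphism $\Hilb^\ell(X)\to\Hilb^\ell(X)_{\alpha,\beta}$ identifies $Z$ and $Z'$, for $Z\neq Z'$, exactly when they lie in a common $W\in\alpha$ such that $\cI_{Z/W}$ and $\cI_{Z'/W}$ have the same stable factors.
\end{thm}

The members of $\alpha$ may be non-normal, reducible or non-reduced. When they are integral, we obtain the contraction in every characteristic.

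\paragraph{\textbf{Applications to contractions.}}
For integral curves with arbitrary singularities, the Abel--Jacobi fibres in $\Hilb^\ell(X)$ can be contracted for all large $\ell$ (Corollary~\ref{cor:AJ}). In \cite{FM} singular curves are allowed only on surfaces. For $\ell=1$ and in characteristic $0$, the construction recovers the fibres of every contraction with $Rg_*\cO=\cO$ and fibres of dimension at most one (Corollary~\ref{cor:rat}).

Some hypothesis beyond the openness of $\alpha$ is needed, since an isolated rational curve need not be contractible \cite[\S5]{Jim92}. Our second result finds the exact hypothesis. It makes no assumption on normal bundles.

\begin{thm}[see Theorem~\ref{thm:curves}]\label{thm:intro2}
Let $X$ be a separated scheme of finite type, in any characteristic. Let $C=C_1\cup\dots\cup C_n\subset X$ be a connected union of smooth rational curves, and let $\Lambda$ be the noncommutative deformation algebra of the sheaves $\cO_{C_i}(-1)$. Then $\dim\Lambda<\infty$ if and only if $C$ has a contraction $f:X\to\overline X$ to a point with $Rf_*\cO_X=\cO_{\overline X}$. If $X$ is projective, this happens if and only if $(\alpha,\{\cO_{C_i}(-1)\}_i,1)$ is saturated for some $\alpha$.
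\end{thm}

\begin{coroll}\label{cor:conj}
Suppose in addition that the characteristic is $0$, that $X$ is smooth of dimension at least $2$, and that $K_X\cdot C_i\leq0$ for all $i$. Then $C$ can be contracted to a point, formally or as an algebraic space, if and only if $\dim\Lambda<\infty$.
\end{coroll}

\paragraph{\textbf{Comparison with earlier work.}}
For Calabi--Yau threefolds, Corollary~\ref{cor:conj} is the contraction conjecture \cite[Conj.~1.5]{BW23}; see also \cite{Kaw20}. Donovan and Wemyss proved that contractibility implies finite dimensionality \cite{DW16,DW19}. The converse was known for a single curve with normal bundle other than $\cO(1)\oplus\cO(-3)$ \cite[1.10]{BW21}. It is listed as a conjecture in the recent survey \cite[\S1.6]{Wem26}, where contractibility is established for explicit families. The new step here is Proposition~\ref{prop:key}, which shows that the surjectivity required for saturation is automatic when $\dim\Lambda<\infty$.

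The idea of obtaining contractions from good moduli spaces of non-pure sheaves is due to \cite{FM}. Our pairs are close to Bridgeland's perverse point sheaves \cite{Bri02}, whose definition presupposes a contraction. The lattice arguments adapt those of \cite[\S7]{AHLH}. The thickenings in Section~\ref{sec:curves} are modelled on the computation of Artin's fundamental cycle \cite{Art62,Lau72}.

Unlike \cite{FM}, we work over an algebraically closed field, we record the map $\sigma$, and our stack is in general only locally closed in the stack of all pairs. Remark~\ref{rem:compare} compares the two constructions. We do not treat the surgeries of \cite[\S6]{FM}, and we do not claim that saturation is necessary when $\ell\geq2$.

\paragraph{\textbf{Notation and conventions.}}
The ground field $k$ is algebraically closed, and $K$ denotes an arbitrary algebraically closed extension of $k$. Sheaves are coherent. Until Section~\ref{sec:curves}, $X$ is a projective scheme with a fixed polarization. We write $P_F$ for the Hilbert polynomial, and stability is in the sense of Gieseker. For $V\subset W\subset X$ we put $\cI_{V/W}=\cI_V/\cI_W$. A full subcategory of an abelian category is \emph{wide} if it is closed under kernels, cokernels and extensions.

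\section{Statement of the main result}

We first introduce the ambient stack of pairs, and then define saturation and the substack $\cU$.

\subsection{Moduli of pairs}

Fix $\ell\geq1$. Let $\cP$ be the stack whose $T$-points are pairs $(F,\sigma)$, where $F$ is a $T$-flat family of sheaves on $X$ with Hilbert polynomial $P_{\cO_X}-\ell$ and $\sigma:F\to\cO_{X_T}$ is any map. By \cite[7.7.8]{EGA}, $\cP$ is affine and of finite type over the stack of coherent sheaves. So it is algebraic and locally of finite type, with affine diagonal. The open substack where $\sigma$ is fibrewise injective is $\Hilb^\ell(X)$.

Let $M(X)$ be the disjoint union of the projective moduli spaces of semistable sheaves of positive dimension on $X$ \cite{Sim94,Lan04}.

\subsection{The substack $\cU$}

\begin{setup}\label{setup}
Let $\alpha\subset\Hilb(X)$ be open, closed and of finite type, with members of positive dimension. Put $\alpha^+=\alpha\sqcup\Hilb^\ell(X)$. Let $\beta\subset M(X)$ be a quasi-compact closed subset. We write $\cS(K)$ for the set of stable factors of the $K$-points of $\beta$, and $\cT(K)$ for the category of their iterated extensions, including $0$.
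\end{setup}

\begin{defn}\label{def:sat}
The triple $(\alpha,\beta,\ell)$ is \emph{saturated} if the following hold for all $K$.
\begin{enumerate}[label=(S\arabic*)]
\item Every nonzero map between members of $\cS(K)$ is an isomorphism.
\item If $W\in\alpha(K)$ and $Z\subset W$ has length $\ell$, then $\cI_{Z/W}\in\cT(K)$.
\item If $W\in\alpha^+(K)$ and $S\in\cS(K)$, then every nonzero map $\cI_W\to S$ is surjective, and its kernel is the ideal of a member of $\alpha(K)$.
\end{enumerate}
\end{defn}

Condition (S1) is automatic if all members of $\beta$ have the same reduced Hilbert polynomial. A member of $\alpha^+(K)$ is \emph{maximal} if it is maximal for inclusion. Every member lies in a maximal one, because only finitely many Hilbert polynomials occur.

\begin{defn}
Let $|\cU|\subset|\cP|$ be the set of geometric points $(F,\sigma)$ such that $\ker\sigma\in\cT(K)$ and $\coker\sigma=\cO_W$ with $W\in\alpha^+(K)$.
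\end{defn}

\begin{thm}\label{thm:main}
Suppose that $(\alpha,\beta,\ell)$ is saturated.
\begin{enumerate}
\item The set $|\cU|$ underlies a locally closed substack $\cU\subset\cP$ of finite type, which contains $\Hilb^\ell(X)$ as an open substack. It is open if $\cT$ is closed under deformation.
\item In characteristic $0$, the stack $\cU$ has a proper good moduli space $\Hilb^\ell(X)_{\alpha,\beta}$.
\item Each $Z\in\Hilb^\ell(X)(k)$ lies in a unique maximal $W_Z\in\alpha^+(k)$. The morphism $f:\Hilb^\ell(X)\to\Hilb^\ell(X)_{\alpha,\beta}$ satisfies $f(Z)=f(Z')$ if and only if $W_Z=W_{Z'}$ and the sheaves $\cI_{Z/W_Z}$, $\cI_{Z'/W_{Z'}}$ have the same composition factors in $\cT(k)$. It is an open immersion on the locus of those $Z$ that lie in no member of $\alpha$.
\item Suppose that no $\cI_{Z/W_Z}$ has a repeated composition factor. Then (2) and (3) hold in any characteristic, with $\cU$ replaced by the schematic closure of $\Hilb^\ell(X)$ in $\cU$.
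\end{enumerate}
\end{thm}

Part (1) follows from Propositions~\ref{prop:bounded} and~\ref{prop:locclosed}. The other parts are proved in \S\ref{subsec:gms}. In Sections~\ref{sec:closed} and~\ref{sec:gms} we assume that $(\alpha,\beta,\ell)$ is saturated.

\section{Local closedness and boundedness of the stack}\label{sec:closed}

We identify the points of $\cU$ with objects of an abelian category of finite length, and study how these objects specialize. Local closedness and all the valuative criteria will follow from this.

\subsection{A category of triples}

For a Noetherian $k$-algebra $R$, let $\cC(R)$ be the abelian category of triples $(F,V,\sigma)$, where $F$ is a sheaf on $X_R$, $V$ is a finite $R$-module, and $\sigma:F\to V\otimes_R\cO_{X_R}$ is a map. Kernels and cokernels are computed componentwise. Over a field, the \emph{rank} of a triple is $\dim V$. We regard a sheaf in $\cT(K)$ as a triple of rank $0$. We regard a pair, and in particular an ideal $\cI_W\subset\cO_{X_K}$, as a triple of rank $1$.

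Let $\cA(K)\subset\cC(K)$ consist of the iterated extensions of members of $\cS(K)$ and of ideals of maximal members of $\alpha^+(K)$.

\begin{lemma}\label{lem:A}
\begin{enumerate}
\item $\cA(K)$ is wide and of finite length, and the generators just listed are its simple objects. Its objects of rank $0$ form $\cT(K)$.
\item If $W\in\alpha^+(K)$ and $W\subset W'$ satisfy $\cI_{W/W'}\in\cT(K)$, then $W'\in\alpha^+(K)$.
\item A $K$-point of $\cP$ lies in $|\cU|$ if and only if it lies in $\cA(K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We use Ringel's lemma \cite[1.2]{Rin76}: if a set of objects has endomorphism rings $K$ and no nonzero maps between distinct members, then their iterated extensions form a wide subcategory with these objects as its simples. A nonzero map of triples $\cI_W\to\cI_{W'}$ is a multiple of an inclusion, so it forces $W=W'$ when both are maximal. A map of triples $S\to\cI_W$ is zero because $\cI_W\to\cO_{X_K}$ is injective. For $W$ maximal, $\Hom(\cI_W,S)=0$ by (S3). Together with (S1), this verifies the hypothesis.

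(2) Apply (S3) to a simple quotient of $\cI_{W/W'}$, and use induction on the length.

(3) Given $W\in\alpha^+(K)$, choose $Z\subset W\subset W_0$ with $Z$ of length $\ell$ and $W_0$ maximal. Then $\cI_{W/W_0}=\ker(\cI_{Z/W_0}\to\cI_{Z/W})$ lies in $\cT(K)$ by (S2), so $\cI_W\in\cA(K)$. A point of $|\cU|$ is an extension of such an $\cI_W$ by $\ker\sigma$, so it lies in $\cA(K)$.

Conversely, let $(F,\sigma)\in\cP(K)$ lie in $\cA(K)$, and write $\coker\sigma=\cO_W$. Since $P_{\cO_W}=\ell+P_{\ker\sigma}$, the scheme $W$ contains some $Z$ of length $\ell$. Then $\sigma$ defines a morphism $(F,\sigma)\to\cI_Z$ in $\cA(K)$. Its kernel $\ker\sigma$ and its cokernel $\cI_{Z/W}$ have rank $0$, so they lie in $\cT(K)$. By (2), $W\in\alpha^+(K)$.
\end{proof}

\subsection{Lattices}

Let $R=\kappa[[\pi]]$, with $\kappa\supset k$ algebraically closed, and let $\cB\subset\cC(\kappa)$ be wide. A \emph{$\cB$-lattice} is an object $M\in\cC(R)$ without $\pi$-torsion such that $M/\pi M\in\cB$. Objects of $\cC(R)$ killed by a power of $\pi$ are viewed in $\cC(\kappa)$ by restriction of scalars.

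\begin{lemma}\label{lem:lattice}
\begin{enumerate}
\item Let $\varphi:M\to M'$ be a map of $\cB$-lattices, and let $N$ be the $\pi$-torsion of $\coker\varphi$. Then $N\in\cB$, and $\ker\varphi$, $\operatorname{im}\varphi$ and $(\coker\varphi)/N$ are $\cB$-lattices.
\item Let $M,M'$ be $\cB$-lattices with the same generic fibre. Put $M_i=M\cap\pi^iM'$ and $\gr_i=M_i/(\pi M_{i-1}+M_{i+1})$. Then $\gr_i\in\cB$, and both $M/\pi M$ and $M'/\pi M'$ have finite filtrations with graded pieces $\gr_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $Q=\coker\varphi$ and $Q'=Q/N$. For all $n$, the objects $M/\pi^nM$ and $M'/\pi^nM'$ lie in $\cB$, and hence so does $Q/\pi^nQ$. Choose $n$ with $\pi^nN=0$. Then
\[Q'/\pi Q'\cong\ker(Q/\pi^{n+1}Q\to Q/\pi^nQ),\qquad N=\ker(Q/\pi^nQ\to Q'/\pi^nQ').\]
So $Q'$ is a $\cB$-lattice and $N\in\cB$. Therefore $\widetilde I=\ker(M'\to Q')$ is a $\cB$-lattice. For $I=\operatorname{im}\varphi$ we have $\widetilde I/I=N$, which gives the exact sequence
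\[0\to N[\pi]\to I/\pi I\to\widetilde I/\pi\widetilde I\to N/\pi N\to0.\]
Hence $I$ is a $\cB$-lattice, and so is the kernel of $M\to I$.

(2) For large $n$, $M_i$ is the kernel of the difference map $M\oplus\pi^iM'\to\pi^{-n}M$, so it is a $\cB$-lattice. The object $\gr_i$ is killed by $\pi$ and is the cokernel of a map $M_{i-1}\oplus M_{i+1}\to M_i$, so it lies in $\cB$. The filtrations are given by the images of $M_i$ in $M/\pi M$ and of $\pi^{-i}M_i$ in $M'/\pi M'$.
\end{proof}

Let $L$ be an algebraic closure of $\kappa((\pi))$. Let $\cG\subset\cC(L)$ consist of the triples that arise from an $\cA(\kappa)$-lattice over some finite extension of $R$. Such an extension is again a power series ring over $\kappa$, and we pass to finite extensions freely.

\begin{lemma}\label{lem:G}
\begin{enumerate}
\item $\cG$ is wide. If $M$ is an $\cA(\kappa)$-lattice and $B\subset M_L$ lies in $\cG$, then $M\cap B$ and $M/(M\cap B)$ are $\cA(\kappa)$-lattices.
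\item $\cA(L)\subset\cG$, and $\cA(L)$ is closed under subobjects and quotients in $\cG$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A map of generic fibres extends to given lattices after multiplication by a power of $\pi$. So Lemma~\ref{lem:lattice}(1) gives everything except closure under extensions. Let $0\to A\to E\to B\to0$ be exact, and let $A_R,B_R$ be $\cA(\kappa)$-lattices in $A,B$. Choose a finitely generated $E'\subset E$ with image $B_R$, and choose $n$ with $E'\cap A\subset\pi^{-n}A_R$. Then $E'+\pi^{-n}A_R$ is an extension of $B_R$ by $\pi^{-n}A_R$, so it is an $\cA(\kappa)$-lattice in $E$.

(2) By the Jordan--H\"older theorem, it suffices to show that each simple object of $\cA(L)$ lies in $\cG$ and is simple there.

\noindent\textbf{Case of $S\in\cS(L)$.} Choose a semistable $G$, possibly zero, with $[S\oplus G]\in\beta(L)$. By Langton's theorem \cite[2.B.1]{HL}, $S$ and $G$ have flat models with semistable special fibres $S_\kappa$ and $G_\kappa$. Since $\beta$ is closed, $[S_\kappa\oplus G_\kappa]\in\beta(\kappa)$. So the stable factors of $S_\kappa$ lie in $\cS(\kappa)$, and $S\in\cG$. Let $0\neq B\subset S$ lie in $\cG$. By (1), its limit is a subobject of $S_\kappa$ in $\cA(\kappa)$, so it is an iterated extension of stable factors of $S_\kappa$. Thus $B$ has the same reduced Hilbert polynomial as $S$, and $B=S$ by stability.

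\noindent\textbf{Case of $\cI_W$ with $W$ maximal.} The flat limit $W_\kappa$ lies in $\alpha^+(\kappa)$ because $\alpha^+$ is closed, so $\cI_W\in\cG$. A nonzero subobject in $\cG$ has the form $\cI_{W'}$ with $W'\supset W$. By (1), the flat limits satisfy $\cI_{W_\kappa/W'_\kappa}\in\cT(\kappa)$. By Lemma~\ref{lem:A}(2), $W'_\kappa\in\alpha^+(\kappa)$. Since $\alpha^+$ is open, $W'\in\alpha^+(L)$, and so $W'=W$.
\end{proof}

\begin{coroll}\label{cor:val}
Every $L$-point of $|\cU|$ extends, over a finite extension of $R$, to a family in $\cP$ with special fibre in $|\cU|$.
\end{coroll}

\begin{proof}
Take an $\cA(\kappa)$-lattice $(F,V,\sigma)$ in it, choose a generator of $V$, and apply Lemma~\ref{lem:A}(3).
\end{proof}

\subsection{Boundedness and local closedness}

\begin{prop}\label{prop:bounded}
The set $|\cU|$ is constructible and lies in a quasi-compact open substack of $\cP$.
\end{prop}

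\begin{proof}
The members of $\cS$ are stable and have finitely many Hilbert polynomials, so they form a bounded family. Membership in $\cS$ is a constructible condition, by Chevalley's theorem applied to the direct sum maps of $M(X)$.

On $|\cU|$, the polynomial $P_{\ker\sigma}=P_{\cO_W}-\ell$ takes finitely many values. Evaluating at an integer where all $P_S$ with $S\in\cS$ are positive bounds the length of $\ker\sigma$ in $\cT$. So $F$ is an iterated extension of boundedly many sheaves from bounded families, and $|\cU|$ is bounded.

Over a base of finite type, $|\cU|$ is the image of a subset of finitely many relative flag Quot schemes. This subset consists of the flags $0=F_0\subset\dots\subset F_r\subset F$ such that $F_j/F_{j-1}\in\cS$ and $\sigma$ identifies $F/F_r$ with the ideal of a member of $\alpha^+$. It is constructible, so Chevalley's theorem applies again.
\end{proof}

\begin{prop}\label{prop:locclosed}
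The set $|\cU|$ is locally closed. A $k$-point $(F,\sigma)$ of $|\cU|$ is interior to $|\cU|$ if, for every subobject of $\ker\sigma$ in $\cT(k)$, all its deformations over $k[[\pi]]$ have geometric generic fibre in $\cT$.
\end{prop}

\begin{proof}
Consider a family over $k[[\pi]]$ with special fibre in $|\cU|$. Let $y\in\cP(L)$ be its geometric generic fibre, so that $y\in\cG$. By constructibility and curve selection, it suffices to show that $y\in\cA(L)$ in the following two cases.

\noindent\textbf{Case 1: $y$ lies in the closure of $|\cU|$.} By curve selection over $L$, there is a family $M$ over $L[[t]]$ with special fibre $y$ and generic fibre in $|\cU|$. By Corollary~\ref{cor:val}, after a finite extension there is a second family $M'$ with the same generic fibre and with special fibre $y'\in\cA(L)$. Apply Lemma~\ref{lem:lattice}(2) over $L[[t]]$ with $\cB=\cG$. It shows that $y$ is an iterated extension of subquotients of $y'$ in $\cG$. These lie in $\cA(L)$ by Lemma~\ref{lem:G}(2).

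\noindent\textbf{Case 2: the special fibre satisfies the hypothesis of the second assertion.} Write $\coker\sigma_y=\cO_W$, and choose $Z\subset W$ of length $\ell$. The map $y\to\cI_Z$ is a morphism in $\cG$, so its kernel $\ker\sigma_y$ and its image $\cI_W$ lie in $\cG$. By Lemma~\ref{lem:G}(2), $\cI_W\in\cA(L)$. By Lemma~\ref{lem:G}(1), the limit of $\ker\sigma_y$ is a subobject of $\ker\sigma$ in $\cT(k)$. So $\ker\sigma_y\in\cT(L)$ by hypothesis.
\end{proof}

Choose an open substack of $\cP$ in which $|\cU|$ is closed. We define $\cU$ as the union, inside it, of the reduced substack on $|\cU|$ and the schematic closure of the interior of $|\cU|$. Then every open substack of $\cP$ contained in $|\cU|$, such as $\Hilb^\ell(X)$, is an open substack of $\cU$.

\section{Existence of the moduli space}\label{sec:gms}

We use the following criterion \cite[Thm.~5.4]{AHLH}. Consider a stack of finite type over $k$ with affine diagonal, whose closed points have linearly reductive stabilizers. If it is $\Theta$-reductive and S-complete, and satisfies the existence part of the valuative criterion for properness, then it has a proper good moduli space.

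\subsection{$\Theta$-reductivity and S-completeness}

For a discrete valuation ring $R$, put $\Theta_R=[\mathbb A^1_R/\mathbb G_m]$ and $\ST_R=[\Spec(R[s,t]/(st-\pi))/\mathbb G_m]$. The two conditions ask that maps extend uniquely over the closed point $\mathfrak o$ of these stacks.

\begin{prop}\label{prop:val}
The stack $\cU$ is $\Theta$-reductive and S-complete.
\end{prop}

\begin{proof}
The stack of coherent sheaves has both properties \cite[\S7]{AHLH}. So does $\cP$, which is affine over it. Since $\Theta_R$ and $\ST_R$ are reduced, we only have to show that the extension to $\cP$ sends $\mathfrak o$ into $|\cU|$. This can be checked after extending $R$, so we take $R=\kappa[[\pi]]$.

\noindent\textbf{Case of $\Theta_R$.} We are given an $\cA(\kappa)$-lattice $M$ and a filtration of its generic fibre by subtriples, whose associated graded object lies in $\cA(L)$. A wide subcategory is closed under direct summands, so each step of the filtration lies in $\cA(L)\subset\cG$. The extension to $\Theta_R$ is obtained by intersecting the filtration with $M$. By Lemma~\ref{lem:G}(1), the graded pieces are $\cA(\kappa)$-lattices. The image of $\mathfrak o$ is the sum of their special fibres, so it lies in $\cA(\kappa)$.

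\noindent\textbf{Case of $\ST_R$.} We are given two $\cA(\kappa)$-lattices $M,M'$ with the same generic fibre. The extension is the pushforward from $\ST_R\setminus\mathfrak o$, which is the graded object $\bigoplus_iM\cap\pi^iM'$. Its fibre at $\mathfrak o$ is $\bigoplus_i\gr_i$, which lies in $\cA(\kappa)$ by Lemma~\ref{lem:lattice}(2).
\end{proof}

\subsection{Good moduli space}\label{subsec:gms}

\begin{thm}\label{thm:gms}
Let $\cV\subset\cU$ be a closed substack. Suppose that the characteristic is $0$, or that no $k$-point of $\cV$ has a repeated composition factor in $\cA(k)$. Then $\cV$ has a proper good moduli space. Two $k$-points have the same image in it if and only if they have the same composition factors.
\end{thm}

\begin{proof}
Index a composition series of a $k$-point so that the factor of rank one has degree $0$. The Rees construction then degenerates the point, inside $\cU$, to the direct sum of its factors. So a closed point has the form $\cI_W\oplus\bigoplus S_i^{\oplus m_i}$, with $W$ maximal and the $S_i$ distinct. Its stabilizer is $\prod\mathrm{GL}_{m_i}$, which is linearly reductive under either hypothesis. Proposition~\ref{prop:val} and Corollary~\ref{cor:val} pass to closed substacks, so the criterion applies.

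Two $k$-points have the same image if and only if their closures meet \cite[Thm.~4.16]{Alp13}. Points with the same factors have a common degeneration. Conversely, suppose that $x'$ lies in the closure of $x$. Then $x'$ is the special fibre of a family over $k[[\pi]]$ whose generic fibre is that of the constant family $x$. By Lemma~\ref{lem:lattice}(2), $x$ and $x'$ have the same factors.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)--(4)]
Part (2) is the case $\cV=\cU$. If $W\supset Z$ is maximal, then the factors of $\cI_Z$ are $\cI_W$ and the factors of $\cI_{Z/W}$. This gives the uniqueness of $W_Z$ and the description of the fibres.

The subschemes $Z$ lying in no member of $\alpha$ form an open set, because $\alpha$ is proper. Their ideals are simple in $\cA(k)$, so each is the only $k$-point in its fibre. Hence this open subscheme of $\cU$ is the preimage of an open subspace of $\Hilb^\ell(X)_{\alpha,\beta}$. That subspace is its good moduli space, so the two are isomorphic.

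For (4), a $k$-point in the closure of $\Hilb^\ell(X)$ is the limit of a $k((\pi))$-point of $\Hilb^\ell(X)$. The latter also has a limit $\cI_Z$ in $\Hilb^\ell(X)$. By Lemma~\ref{lem:lattice}(2), the two limits have the same factors. So Theorem~\ref{thm:gms} applies to the closure, and the proof of (3) is unchanged.
\end{proof}

\section{Applications to contractions}

We verify saturation in two situations: for integral subschemes, and under a numerical condition that allows reducible and non-reduced curves.

\subsection{Integral subschemes and Abel--Jacobi contractions}

\begin{prop}\label{prop:LR}
Suppose that the members of $\alpha$ are integral and that (LR) holds over every $K$. Let $\beta$ consist of the rank one torsion-free sheaves on members $Y\in\alpha$ with Hilbert polynomial $P_{\cO_Y}-\ell$. Then $(\alpha,\beta,\ell)$ is saturated, and Theorem~\ref{thm:main}(4) applies.
\end{prop}

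\begin{proof}
The set $\beta$ is closed, being the image of a projective relative moduli space of semistable sheaves on the universal family over $\alpha$. Its members are stable, and they include the sheaves $\cI_{Z/W}$. This gives (S2) and the hypothesis of Theorem~\ref{thm:main}(4).

A nonzero map from a member supported on $Y$ to one supported on $Y'$ forces $Y'\subset Y$. Then $Y'=Y$ by (LR), and the map is an isomorphism by comparison of Hilbert polynomials. This is (S1).

For $W\in\alpha$, condition (S3) is vacuous by (LR). Let $Z$ have length $\ell$, and let $S\in\cS$ be supported on $Y$. A nonzero map $\cI_Z\to S$ factors through an injection $\cI_Z\cdot\cO_Y\to S$. The source has colength at most $\ell$ in $\cO_Y$. Comparing Hilbert polynomials shows that $Z\subset Y$ and that the map is surjective with kernel $\cI_Y$.
\end{proof}

\begin{remark}\label{rem:compare}
In the setting of \cite{FM}, a sheaf $F$ with trivialized determinant carries the canonical map $\sigma:F\to\det F\cong\cO_X$. This turns their sheaves into points of $\cU$, which are interior points by Proposition~\ref{prop:locclosed} and \cite[Lem.~3.5]{FM}. By Theorem~\ref{thm:main}(3) and \cite[Rem.~1.3]{FM}, the two morphisms out of $\Hilb^\ell(X)$ have the same fibres.
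\end{remark}

\begin{coroll}\label{cor:AJ}
Let $X$ be a projective scheme in any characteristic, and suppose that the members of $\alpha$ are integral curves. Let $Y_\ell$ be the scheme of flags $Z\subset W$, with $W\in\alpha$ and $Z$ of length $\ell$. Suppose that $\psi:Y_\ell\to\Hilb^\ell(X)$ is a closed immersion; this holds for all large $\ell$. Then there is a morphism from $\Hilb^\ell(X)$ to a proper algebraic space which is an open immersion off $Y_\ell$, and whose other nonempty fibres are, as sets, the fibres of the Abel--Jacobi map $(Z\subset W)\mapsto\cI_{Z/W}$.
\end{coroll}

\begin{proof}
Let $\beta$ be the image of $Y_\ell$ in $M(X)$. We claim that $\psi$ is a closed immersion if and only if $\Hom(\cI_W,\cI_{Z/Y})=0$ for all $W\in\alpha$ and all $(Z\subset Y)\in Y_\ell$. For $W=Y$, this group is the relative tangent space of $\psi$. For $W\neq Y$, a nonzero element embeds $\cI_W\cdot\cO_Y$ in $\cI_{Z/Y}$. Then $W\cap Y$ has length at least $\ell$, so $\psi$ is not injective. Conversely, if $Z\subset W\cap Y$ with $W\neq Y$, then the natural map $\cI_W\to\cI_{Z/Y}$ is nonzero. Since $\psi$ is proper, the claim follows.

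Given this vanishing, the proof of Proposition~\ref{prop:LR} shows that $(\alpha,\beta,\ell)$ is saturated, and Theorem~\ref{thm:main}(4) applies. Finally, choose $m$ such that all $\cI_W(m)$ are globally generated. If $\ell>m\deg Y$, then $H^0(\cI_{Z/Y}(m))=0$, which gives the vanishing.
\end{proof}

\subsection{A numerical criterion}

Let $g:X\to B$ be a morphism to a separated algebraic space of finite type. Call $V\subset X$ \emph{contracted} if $g(V)$ is finite; this condition is open and closed in $\Hilb(X)$. Fix $\mu\in\mathbb Q$. For a sheaf $F$ of dimension at most one, put $\theta(F)=\chi(F)+\mu\deg F$, where $\deg F$ is the linear coefficient of $P_F$.

\begin{prop}\label{prop:num}
Suppose that $\theta(\cO_V)\geq\ell$ for every contracted $V$ of dimension one, and that equality occurs only in bounded degree. Let $\alpha$ be the set of such $V$ for which equality holds, and let $\beta$ be the set of classes $[\cI_{Z/W}]$ with $W\in\alpha$ and $Z\subset W$ of length $\ell$. Then $(\alpha,\beta,\ell)$ is saturated.
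\end{prop}

\begin{proof}
The set $\alpha$ is open and closed, and involves finitely many Hilbert polynomials. We have $\theta(\cI_{Z/W})=0$. Every quotient of $\cI_{Z/W}$ has the form $\cI_{Z/V}$, so it has $\theta\geq0$. Hence $\cI_{Z/W}$ is semistable. So $\beta$ is the image in $M(X)$ of a projective flag scheme, and (S1) and (S2) hold.

A nonzero map $\cI_W\to S$ has image $\cI_{W/W'}$, where $W'$ is contracted and of dimension one. Then $\theta(\cI_{W/W'})=\theta(\cO_{W'})-\ell\geq0$. Since $S$ is stable with $\theta(S)=0$, the image is $S$, and $W'\in\alpha$.
\end{proof}

\begin{coroll}\label{cor:rat}
Suppose that $Rg_*\cO_X=\cO_B$ and that the fibres of $g$ have dimension at most one. Then Proposition~\ref{prop:num} applies with $\ell=1$ and $\mu=0$. In characteristic $0$, the morphisms $g$ and $f:X\to\Hilb^1(X)_{\alpha,\beta}$ have the same fibres, as sets.
\end{coroll}

\begin{proof}
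A contracted $V$ has $H^1(\cO_V)=0$, so $\chi(\cO_V)\geq1$. Equality means that $H^0(\cO_V)=k$. Then $V$ lies in a scheme-theoretic fibre of $g$, which bounds its degree. In particular, points identified by $f$ are identified by $g$. Conversely, the fibres of $g$ are connected, and each irreducible curve $C$ in a fibre is a copy of $\PP^1$ belonging to $\alpha$. For $p\in C$, the factors of $\cI_p$ are $\cO_C(-1)$ and those of $\cI_C$. So $f$ is constant on $C$.
\end{proof}

\begin{example}[Reducible fibres]
In characteristic $0$, let $g:X\to B$ be a relatively minimal smooth elliptic surface with a section, whose fibres are integral or of type $I_2$ or $III$. Choose a polarization with equal degrees on the two components of each reducible fibre. Take $\ell=2$ and $\mu=2/d$, where $d$ is the degree of a fibre. A multiple $aF$ of an integral fibre has $\theta=2a$. A divisor $aC_1+bC_2$ in a reducible fibre has $\theta=(a-b)^2+a+b$. Isolated and embedded points increase $\theta$. So Proposition~\ref{prop:num} applies, and $\alpha$ consists of the fibres and their components. We obtain a contraction of $\Hilb^2(X)$, although $\alpha$ has reducible members and $\Hom(\cI_{C_1},\cO_{C_2}(-2))\neq0$.
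\end{example}

\section{Contractions of rational curves}\label{sec:curves}

In this section $X$ is a separated scheme of finite type over $k$, in any characteristic. We fix a connected reduced curve $C=C_1\cup\dots\cup C_n\subset X$ with $C_i\cong\PP^1$, and write $\fX$ for the completion of $X$ along $C$. We construct a canonical kind of thickening of $C$, show that it gives a formal morphism with closed fibre $C$, and then show that no other curves are contracted.

\subsection{Statement}

Put $S_i=\cO_{C_i}(-1)$, and let $\cT$ be the wide subcategory of their iterated extensions. Its objects are \emph{acyclic}, meaning that all their cohomology vanishes. Let $\Lambda$ be the base of the versal $n$-pointed noncommutative deformation of $S_1,\dots,S_n$. We need only the following fact \cite[Prop.~4.1, Thm.~4.8, Cor.~4.11]{Kaw18}: $\dim\Lambda<\infty$ if and only if there exists $U\in\cT$ with
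\begin{equation}\label{eq:U}
\Hom(U,S_i)=k\quad\text{and}\quad\Ext^1(U,S_i)=0\quad\text{for all }i.
\end{equation}
Such a $U$ is a projective generator of $\cT$, so $\cT$ is then the category of finite modules over the finite-dimensional algebra $\End(U)$.

A \emph{contraction} of $C$ is a proper surjection $f:X\to\overline X$ onto a separated algebraic space of finite type, which sends $C$ to a point $x$ and restricts to an isomorphism $X\setminus C\to\overline X\setminus x$. A \emph{formal contraction} is a proper morphism $g:X'\to\Spec R$ which is an isomorphism over the punctured spectrum, and whose completion along the closed fibre is $\fX$. Here $R$ is a complete Noetherian local $k$-algebra with residue field $k$. Either kind of contraction is \emph{rational} if the derived pushforward of $\cO$ is $\cO$.

The completion of a formal contraction is a formal modification in the sense of \cite[\S1]{Art70}. By \cite[Thm.~3.1]{Art70}, it is therefore the completion of a contraction of $C$ in $X$.

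\begin{thm}\label{thm:curves}
The following are equivalent:
\begin{enumerate}[label=(\alph*)]
\item $\dim\Lambda<\infty$;
\item $C$ has a rational formal contraction;
\item $C$ has a rational contraction.
\end{enumerate}
If $X$ is projective, they are also equivalent to:
\begin{enumerate}[label=(\alph*),start=4]
\item $(\alpha,\{S_1,\dots,S_n\},1)$ is saturated for some $\alpha$.
\end{enumerate}
\end{thm}

\subsection{Fundamental thickenings}

\begin{defn}
A \emph{thickening} is a nonempty closed subscheme $W\subset X$ with support contained in $C$. It is \emph{admissible} if $\cI_{p/W}\in\cT$ for every closed point $p\in W$. It is \emph{fundamental} if, in addition, $\Hom(\cI_W,S_i)=0$ for all $i$.
\end{defn}

A reduced point of $C$ is admissible. Every admissible $W$ has $H^0(\cO_W)=k$ and $H^1(\cO_W)=0$. If $\Hom(\cI_W,S_i)\neq0$, then $W$ meets $C_i$, because $H^0(S_i)=0$.

\begin{lemma}\label{lem:step}
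Let $W$ be admissible.
\begin{enumerate}
\item The kernel of a surjection $\cI_W\to S_i$ defines an admissible thickening $W'$.
\item If $W$ is fundamental, then $C\subset W$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $p\in W$, the sheaf $\cI_{p/W'}$ is an extension of $\cI_{p/W}$ by $S_i$, so it lies in $\cT$. Taking $p\in W\cap C_i$, we see that $\cI_{C_i/W'}=\ker(\cI_{p/W'}\to\cI_{p/C_i})$ lies in $\cT$. For any $q\in C_i$, the sheaf $\cI_{q/W'}$ is an extension of $S_i$ by $\cI_{C_i/W'}$, so it lies in $\cT$ as well.

(2) If $C_i$ meets $W$ but is not contained in it, then $\cI_W\cdot\cO_{C_i}\cong\cO_{C_i}(-d)$ with $d\geq1$. This gives a nonzero map $\cI_W\to S_i$. Now use the connectedness of $C$.
\end{proof}

\begin{prop}\label{prop:key}
If $\dim\Lambda<\infty$ and $W$ is admissible, then every nonzero map $\varphi:\cI_W\to S_i$ is surjective.
\end{prop}

\begin{proof}
Suppose that the image of $\varphi$ is $\cO_{C_i}(-d)$ with $d\geq2$. Choose $p\in W\cap C_i$. After changing the embedding of $\cO_{C_i}(-d)$ in $S_i$, we may assume that $Q=\coker\varphi$ is supported at $p$. Let $E$ be the pushout of $\cI_W\to\cO_X$ along $\varphi$. There are exact sequences
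\[0\to S_i\to E\to\cO_W\to0,\qquad\cO_X\to E\to Q\to0.\]
They give two surjections onto the skyscraper sheaf at $p$:
\[a:E\to\cO_W\to k(p),\qquad b:E\to Q\to k(p).\]
Call their kernels $E_a$ and $E_b$.

Since $\dim\Lambda<\infty$, the category $\cT$ has an injective cogenerator $J$. The sheaf $E_a$ is an extension of $\cI_{p/W}$ by $S_i$, so it is a nonzero object of $\cT$. As $\cT$ is closed under extensions of sheaves, we get
\[\Hom(E_a,J)\neq0,\qquad\Ext^1_X(E_a,J)=0.\]
On the other hand, $E$ and $E_b$ each have a global section with cokernel of finite length. Because $H^0(J)=0$, a map to $J$ kills this section, and $J$ has no nonzero subsheaf of finite length. Hence
\[\Hom(E,J)=\Hom(E_b,J)=0.\]
For $e\in\{a,b\}$ we thus have an exact sequence of finite-dimensional vector spaces
\[0\to\Hom(E_e,J)\to\Ext^1_X(k(p),J)\to\Ext^1_X(E,J)\to\Ext^1_X(E_e,J).\]
Taking $e=a$ gives $\dim\Ext^1_X(k(p),J)>\dim\Ext^1_X(E,J)$. Taking $e=b$ gives $\dim\Ext^1_X(k(p),J)\leq\dim\Ext^1_X(E,J)$. This is a contradiction.
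\end{proof}

\begin{prop}\label{prop:fund}
Each of (a), (b) and (d) implies that a fundamental thickening exists.
\end{prop}

\begin{proof}
We check that, for admissible $W$, all nonzero maps $\cI_W\to S_i$ are surjective and the multiplicities of $W$ along the $C_i$ are bounded. Starting from a point and applying Lemma~\ref{lem:step}(1) repeatedly, we then reach a fundamental thickening.

\noindent\textbf{Case (a).} Surjectivity is Proposition~\ref{prop:key}. Fix $p\in W$, and put $r=\max_i\dim\Hom(\cI_p,S_i)$. Then $\dim\Hom(\cI_{p/W},S_i)\leq r$ for all $i$, so $\cI_{p/W}$ is a quotient of $U^{\oplus r}$. This bounds the multiplicities of the admissible thickenings through $p$, which is all we need.

\noindent\textbf{Case (b).} The fibres of $g$ have dimension at most one, so $H^1(X',-)$ is right exact. Hence $H^1(\cO_V)=0$ for every thickening $V$. Suppose that $\cI_W\to S_i$ has kernel $\cI_V$ and image $\cO_{C_i}(-d)$. The map $H^0(\cO_V)\to H^0(\cO_W)=k$ is surjective, so $H^1(\cO_{C_i}(-d))=0$ and $d=1$. Also, $H^0(\cO_W)=k$ forces $W$ to lie in the scheme-theoretic closed fibre of $g$.

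\noindent\textbf{Case (d).} We have $W\in\alpha^+$ by Lemma~\ref{lem:A}(2). Now use (S3) and the fact that $\alpha$ is of finite type.
\end{proof}

\subsection{Formal functions}

\begin{prop}\label{prop:formal}
Suppose that a fundamental thickening $W$ exists.
\begin{enumerate}
\item $H^1(\cO_V)=0$ for every thickening $V$.
\item Every acyclic sheaf supported on $C$ lies in $\cT$.
\item There are a complete Noetherian local ring $R$ with residue field $k$ and a projective morphism $g:X'\to\Spec R$, with $Rg_*\cO=\cO$, whose completion along the closed fibre is $\fX$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\cI=\cI_W$. We use throughout that $H^1$ is right exact on sheaves supported on $C$.

\noindent\textbf{Step 1. A sheaf $F$ on $W$ with $\Hom(F,S_i)=0$ for all $i$ is globally generated.}
By Serre duality on $C_i$, the group $H^1(F\otimes S_i)$ is dual to $\Hom(F,S_i)$, so it vanishes. By right exactness, $H^1(F\otimes T)=0$ for all $T\in\cT$. For $p\in W$, the sheaf $\cI_pF$ is a quotient of $F\otimes\cI_{p/W}$, so $H^1(\cI_pF)=0$. Hence $H^0(F)\to F\otimes k(p)$ is surjective.

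\noindent\textbf{Step 2. Proof of (1).}
By Step 1, $\cI/\cI^2$ is globally generated, and hence so is every $\cI^m/\cI^{m+1}$. Since $H^1(\cO_W)=0$, we get $H^1(\cI^m/\cI^{m+1})=0$ for all $m\geq0$. So $H^1(\cO_X/\cI^m)=0$ for all $m$. By Lemma~\ref{lem:step}(2), every thickening is contained in one of these.

\noindent\textbf{Step 3. Proof of (2).}
Let $F\neq0$ be acyclic and supported on $C$. Suppose that $\Hom(F,S_i)=0$ for all $i$. Then $F/\cI F$ is globally generated by Step 1. So each $\cI^mF/\cI^{m+1}F$ is globally generated on $W$ and has vanishing $H^1$. Thus the sections of $F/\cI F$ lift to $F$, which contradicts $H^0(F)=0$. So there is a nonzero map $F\to S_i$. Its image has vanishing $H^1$, and therefore equals $S_i$. Its kernel is acyclic, and we conclude by induction on the multiplicity.

\noindent\textbf{Step 4. Proof of (3).}
By the vanishing in Step 2, sections generating $\cI/\cI^2$ lift to functions $y_1,\dots,y_r$ on $\fX$. They generate $\cI\cdot\cO_{\fX}$ by Nakayama's lemma. So they define an adic morphism $\fX\to\Spf k[[y_1,\dots,y_r]]$ with proper closed fibre $W$. An ample line bundle on $W$ lifts to $\fX$, because $H^2$ vanishes on a curve. By Grothendieck's algebraization theorem \cite[5.4.5]{EGA}, $\fX$ is the completion of a projective scheme $X'$ over $k[[y_1,\dots,y_r]]$. Put $R=H^0(\cO_{X'})$. This ring is finite over $k[[y_1,\dots,y_r]]$, and it is local because $C$ is connected. The higher direct images vanish by (1) and the theorem on formal functions.
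\end{proof}

\subsection{Proof of the criterion}

\begin{proof}[Proof of Theorem~\ref{thm:curves}]
\textbf{(a) or (d) implies (b).} Take $g:X'\to\Spec R$ from Propositions~\ref{prop:fund} and~\ref{prop:formal}. Its fibres have dimension at most one. Since $g_*\cO=\cO$, it suffices to show that the fibres over the punctured spectrum are finite.

Suppose not. The locus of one-dimensional fibres is closed, so it contains a prime $\mathfrak p$ with $\dim R/\mathfrak p=1$. The normalization of $R/\mathfrak p$ is $k[[\pi]]$. After a finite extension, the generic fibre of $X'\otimes_Rk[[\pi]]$ contains a geometrically integral curve $\Gamma$ with a rational point. Top cohomology commutes with base change, so $H^1(\cO_\Gamma)=0$ and $\chi(\cO_\Gamma)=1$.

Let $\overline\Gamma$ be the flat closure of $\Gamma$, and let $G\subset\cO_{\overline\Gamma}$ be the ideal of the section extending the rational point. Then $G$ is nonzero and flat over $k[[\pi]]$. The special fibre $V$ of $\overline\Gamma$ is a thickening with $\chi(\cO_V)=1$ and $H^1(\cO_V)=0$. So $G/\pi G=\cI_{p/V}$ is acyclic, and it lies in $\cT$ by Proposition~\ref{prop:formal}(2).

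We claim that a fixed power $\cI_C^N$ kills $G/\pi^mG$ for all $m$. Under (a), the sheaf $G/\pi^mG$ lies in $\cT$, so it is a quotient of a sum of copies of $U$. Under (d), we have $V\in\alpha$ by Lemma~\ref{lem:A}(2). Since $\alpha$ is open, the truncations of $\overline\Gamma$ are pulled back from the universal family over $\alpha$. By (S2) this family is supported on $C\times\alpha$, so it is killed by a power of $\cI_C$. This proves the claim.

Choose $y$ in the maximal ideal of $R$ with $y\notin\mathfrak p$. It vanishes on $C$, so $y^N$ kills every $G/\pi^mG$, and therefore kills $G$. But $y$ acts on $G$ by a nonzero element of $k[[\pi]]$. This contradicts flatness.

\noindent\textbf{(b) implies (a).} We use Van den Bergh's bundle \cite{VdB04}, as in \cite{DW19} and \cite[\S2]{Kaw20}. Choose a line bundle on $C$ of degree one on each $C_i$. It lifts to $\fX$, and algebraizes to a line bundle $\mathcal L$ on $X'$. Generators of the $R$-module $H^1(\mathcal L^{-1})$ define an extension
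\[0\to\mathcal L^{-1}\to\mathcal N\to\cO_{X'}^{\oplus r}\to0\]
with $H^1(\mathcal N)=0$. Since $S_i$ is acyclic, $\Ext^j(\mathcal N,S_i)=H^j(\cO_{C_i})$ for all $j$.

Let $\mathcal N'\subset\mathcal N$ be the subsheaf generated by global sections, and put $U=\mathcal N/\mathcal N'$. Then $H^0(\mathcal N')=H^0(\mathcal N)$ and $H^1(\mathcal N')=0$, so $U$ is acyclic. It is supported on $C$, because $g$ is an isomorphism elsewhere. By Propositions~\ref{prop:fund} and~\ref{prop:formal}(2), $U\in\cT$. Finally $\Hom(\mathcal N',S_i)=0$, so $\Hom(U,S_i)=k$ and $\Ext^1(U,S_i)\subset\Ext^1(\mathcal N,S_i)=0$. This is \eqref{eq:U}.

\noindent\textbf{(b) is equivalent to (c).} Artin's theorem turns a formal contraction into a contraction. Base change to the complete local ring of $x$ goes the other way. Both operations preserve rationality, by the theorem on formal functions.

\noindent\textbf{(c) implies (d).} Apply Corollary~\ref{cor:rat} to the contraction. It gives a saturated triple $(\alpha,\beta,1)$ in which $\alpha$ consists of the one-dimensional thickenings with $H^0(\cO_W)=k$. These include the $C_i$. The members of $\beta$ are acyclic and supported on $C$, so they lie in $\cT$ by Propositions~\ref{prop:fund} and~\ref{prop:formal}(2). Thus $\cS=\{S_1,\dots,S_n\}$. Saturation depends on $\beta$ only through $\cS$.
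\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:conj}]
If $\dim\Lambda<\infty$, apply Theorem~\ref{thm:curves}. Conversely, suppose that $C$ has a contraction or a formal contraction. By Artin's theorem and Stein factorization, it has a contraction $f$ with $f_*\cO_X=\cO_{\overline X}$. The morphism $f$ is birational and $-K_X$ is $f$-nef. Relative Kawamata--Viehweg vanishing \cite[Thm.~1-2-3]{KMM}, applied \'etale locally on $\overline X$, gives $R^jf_*\cO_X=0$ for $j>0$. So (c) holds.
\end{proof}

The finiteness of $\Lambda$ cannot be weakened to the set-theoretic requirement that no multiple of $C$ moves, even when all thickenings have vanishing $H^1$.

\begin{example}
Let $\rho:E\to\PP^1$ be a double cover by an elliptic curve over $\mathbb C$, and let $\mathcal L$ be a non-torsion line bundle of degree $0$ on $E$. Consider the surface
\[X=\Spec_{\PP^1}\Big(\cO\oplus\bigoplus_{m\geq1}\rho_*\mathcal L^{m}\Big),\]
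and let $C\cong\PP^1$ be the zero section. The normalization of $X$ is the total space of $\mathcal L^{-1}$, whose only complete curve is its zero section. So $C$ is the only complete curve in $X$. Each $\rho_*\mathcal L^m$ is acyclic. Hence $H^1(\cO_V)=0$ for every thickening $V$, and $H^0(\cO_{\fX})=\mathbb C$. The last equality shows that $C$ has no contraction. Here the infinitesimal neighbourhoods of $C$ are all admissible, and they form an unbounded family.
\end{example}

\begin{thebibliography}{AHLH23}\footnotesize
\bibitem[Alp13]{Alp13} J.~Alper, \emph{Good moduli spaces for Artin stacks}, Ann. Inst. Fourier 63 (2013).
\bibitem[AHLH23]{AHLH} J.~Alper, D.~Halpern-Leistner, J.~Heinloth, \emph{Existence of moduli spaces for algebraic stacks}, Invent. Math. 234 (2023).
\bibitem[Art62]{Art62} M.~Artin, \emph{Some numerical criteria for contractability of curves on algebraic surfaces}, Amer. J. Math. 84 (1962).
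\bibitem[Art70]{Art70} M.~Artin, \emph{Algebraization of formal moduli II: existence of modifications}, Ann. of Math. 91 (1970).
\bibitem[Bri02]{Bri02} T.~Bridgeland, \emph{Flops and derived categories}, Invent. Math. 147 (2002).
\bibitem[BW21]{BW21} G.~Brown, M.~Wemyss, \emph{Local normal forms of noncommutative functions}, arXiv:2111.05900.
\bibitem[BW23]{BW23} G.~Brown, M.~Wemyss, \emph{Derived deformation theory of crepant curves}, arXiv:2310.06133.
\bibitem[DW16]{DW16} W.~Donovan, M.~Wemyss, \emph{Noncommutative deformations and flops}, Duke Math. J. 165 (2016).
\bibitem[DW19]{DW19} W.~Donovan, M.~Wemyss, \emph{Contractions and deformations}, arXiv:1511.00406.
\bibitem[EGA]{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique III}, Publ. Math. IH\'ES 11 (1961) and 17 (1963).
\bibitem[FM25]{FM} A.~Fernandez Herrero, S.~Makarova, \emph{Moduli of non-pure sheaves and contractions of Hilbert schemes}, arXiv:2508.13395.
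\bibitem[HL10]{HL} D.~Huybrechts, M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge Univ. Press, 2010.
\bibitem[Jim92]{Jim92} J.~Jim\'enez, \emph{Contraction of nonsingular curves}, Duke Math. J. 65 (1992).
\bibitem[Kaw18]{Kaw18} Y.~Kawamata, \emph{On multi-pointed non-commutative deformations and Calabi--Yau threefolds}, Compos. Math. 154 (2018); arXiv:1512.06170.
\bibitem[Kaw20]{Kaw20} Y.~Kawamata, \emph{Non-commutative deformations of perverse coherent sheaves and rational curves}, arXiv:2006.09547.
\bibitem[KMM87]{KMM} Y.~Kawamata, K.~Matsuda, K.~Matsuki, \emph{Introduction to the minimal model problem}, Adv. Stud. Pure Math. 10 (1987).
\bibitem[Lan04]{Lan04} A.~Langer, \emph{Moduli spaces of sheaves in mixed characteristic}, Duke Math. J. 124 (2004).
\bibitem[Lau72]{Lau72} H.~Laufer, \emph{On rational singularities}, Amer. J. Math. 94 (1972).
\bibitem[Rei83]{Rei83} M.~Reid, \emph{Minimal models of canonical $3$-folds}, Adv. Stud. Pure Math. 1 (1983).
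\bibitem[Rin76]{Rin76} C.~M.~Ringel, \emph{Representations of $K$-species and bimodules}, J. Algebra 41 (1976).
\bibitem[Sim94]{Sim94} C.~Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety I}, Publ. Math. IH\'ES 79 (1994).
\bibitem[VdB04]{VdB04} M.~Van den Bergh, \emph{Three-dimensional flops and noncommutative rings}, Duke Math. J. 122 (2004).
\bibitem[Wem26]{Wem26} M.~Wemyss, \emph{The taming of $3$-fold flops}, arXiv:2610.31079.
\end{thebibliography}
\end{document}
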